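\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sE}{\mathcal E}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}

\title{Minimal models for adjoint classes on K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

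\begin{abstract}
Let $X$ be a compact K\"ahler manifold, and let $L$ be a $\Q$-line bundle with a semipositive singular metric whose multiplier ideal is trivial. We prove that $K_X+L$ has a minimal model or a Mori fibre space. The result extends to dlt pairs, to real coefficients and to a large set of transcendental classes.
\end{abstract}

\maketitle

\section{Introduction}

The minimal model program (MMP) replaces a non-uniruled variety by a bimeromorphic one with nef canonical class. For K\"ahler threefolds this is the main theorem of H\"oring and Peternell \cite{HP16}. It has very recently been extended to every dimension, and to pairs. From the analytic point of view a boundary divisor is a very special positive current, and one would like to add to $K_X$ any pseudoeffective class with mild singularities.

We show that this can be done. Write $A_X(v)$ for the log discrepancy of a divisorial valuation $v$, and $\sigma_v(L)$ for the minimal multiplicity along $v$ of a pseudoeffective $(1,1)$-class $L$ \cite{Bou04}. Call a class \emph{quasi-rational} if it has rational degree on every rational curve.

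\begin{theorem}\label{main}
Let $X$ be a strongly $\Q$-factorial compact K\"ahler space with klt singularities, and let $L$ be a $(1,1)$-class on $X$. Suppose that
\begin{enumerate}
\item[(a)] $L$ is a positive linear combination of quasi-rational pseudoeffective classes;
\item[(b)] there is a constant $c<1$ such that $\sigma_v(L)\le c\,A_X(v)$ for all $v$.
\end{enumerate}
Then the $(K_X+L)$-MMP with scaling of a K\"ahler class can be run, and every such MMP terminates. If $K_X+L$ is pseudoeffective, the result is a minimal model
$$X\dashrightarrow X',$$
so $K_{X'}+L'$ is nef. Otherwise the result is a Mori fibre space.
\end{theorem}

Here strongly $\Q$-factorial means that every reflexive sheaf of rank one has an invertible reflexive power. Condition (a) holds for every pseudoeffective $\Q$-line bundle; Remark \ref{remrational} gives transcendental examples. Condition (b) holds for a small multiple of any pseudoeffective class. On a manifold it holds if $L$ contains a positive current with trivial multiplier ideal. We do not assume that $L$ is effective, or that it has a Zariski decomposition on some model.

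The case $L=0$, $\dim X=3$ corresponds to \cite[Thm.1.1]{HP16}; for pairs in low dimension see \cite{DH20,DHP24,DHY23}. Hacon and Xie \cite{HX26} extended \cite{BCHM10} to generalised klt K\"ahler pairs with big boundary. Without bigness, OpenAI \cite{OAI26} constructed minimal models of \emph{projective} generalised lc $\Q$-pairs. Hacon and Wang \cite{HW26} proved termination with scaling for klt K\"ahler pairs with rational boundary, and they point out that the case of generalised pairs is open. Hu and Liu \cite{HL26} treated dlt and lc K\"ahler pairs with real boundary, starting from OpenAI's work on abundance. So, outside the big case, $L$ has been an effective divisor, plus in the projective case the trace of a nef $\Q$-divisor on a higher model. In projective geometry, conditions like (b) occur in the theory of potentially klt pairs \cite{CP16,CJL25}.

Theorem \ref{main} is the case $S=0$ of the following statement.

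\begin{theorem}\label{maindlt}
Let $X$ be a strongly $\Q$-factorial compact K\"ahler space, and let $S$ be a reduced divisor such that $(X,S)$ is dlt. Let $L=\sum_j r_jL_j$, where $r_j>0$ and the $L_j$ are quasi-rational pseudoeffective classes. Suppose that there are constants $0<c<1$ and $C>0$ such that
$$\sigma_v(L)\le c\,A_{X,S}(v)\qquad\text{and}\qquad \sigma_v(L_j)\le C\,A_{X,S}(v)$$
for all $v$ and $j$. Then the conclusions of Theorem \ref{main} hold for $K_X+S+L$.
\end{theorem}

The strategy of the proof comes from \cite{HW26}, which builds on the work of OpenAI. Along an infinite MMP with scaling, the changes in discrepancy converge uniformly, and their limits on valuations of bounded log discrepancy form a countable set. On the other hand, a theorem of OpenAI on cyclic group actions produces uncountably many limits out of unbounded Cartier indices. Sections \ref{seclimits} and \ref{secfrac} put these two ideas, which are not ours, into the form that we need. The steps of the MMP are provided by \cite{HX26}. We do not use abundance.

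We add four things. First, the only role of the boundary is to give the inequality \eqref{basic}, and this follows from a bound on minimal multiplicities alone. Second, real coefficients are handled by bounding a whole subgroup of the local class group, through the limit of its character group in a torus. Third, the final contradiction in \cite{HW26} uses effective base point freeness and vanishing for a Cartier multiple of the adjoint divisor. No such multiple exists here, and we use a valuation whose log discrepancy is bounded on \emph{both} sides of the flip. Finally, the argument can be run on every stratum of $S$, and this replaces special termination.

As a first consequence, the minimal model of a non-uniruled manifold can be adapted to any pseudoeffective line bundle.

\begin{corollary}\label{coradapted}
Let $X$ be a non-uniruled compact K\"ahler manifold, and let $M$ be a pseudoeffective line bundle on $X$. Then there is a bimeromorphic contraction $X\dashrightarrow X'$ onto a compact K\"ahler space with canonical singularities such that $K_{X'}+tM'$ is nef for all sufficiently small $t\ge0$.
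\end{corollary}

\begin{corollary}\label{corzariski}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item[a)] If $c_1(X)=0$, every pseudoeffective line bundle on $X$ has a minimal model. In particular it has a Zariski decomposition on a modification of $X$.
\item[b)] If $-K_X$ has a semipositive singular metric with trivial multiplier ideal, then $-K_X$ has a minimal model.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{corgen}
Let $(X,B+\beta)$ be a generalised lc pair on a compact K\"ahler space, with real boundary $B$. Suppose that the nef part $\beta$ is a positive linear combination of quasi-rational nef classes. If $K_X+B+\beta_X$ is pseudoeffective, the pair has a log minimal model in the sense of Birkar and Shokurov.
\end{corollary}

Theorem \ref{main} is close to optimal. It fails without (a), and it fails for every constant $c>1$ in (b); see Examples \ref{exa} and \ref{exb}. We obtain the borderline case $c=1$ only in the form of Theorem \ref{maindlt}, and we prove nothing about MMPs without scaling.

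\section{Basic notions}

Our terminology follows \cite{KM98}. For a normal compact K\"ahler space $X$ with rational singularities we set $N^1(X)=H^{1,1}_{\rm BC}(X)\subset H^2(X,\R)$, as in \cite[Sect.3]{HP16}. A class is pseudoeffective if its pull-back to a resolution is. All resolutions are K\"ahler, and we identify an $\R$-Cartier divisor with its pull-backs to higher models.

A \emph{valuation} over $X$ is a multiple $v=b\ord_F$, where $b>0$ and $F$ is a prime divisor on a modification of $X$. It is \emph{integral} if $b\in\Z$. Log discrepancies, Lelong numbers $v(T)$ of currents and minimal multiplicities $\sigma_v$ are all homogeneous in $v$.

\begin{remark}\label{remrational}
If $\theta\in N^1(X)$ is quasi-rational, some class in $H^2(X,\Q)$ has the same degree as $\theta$ on every rational curve. On a compact K\"ahler manifold, every linear form on the span of the curve classes is given by a $(1,1)$-class, so quasi-rational classes are dense. Hence condition (a) holds for big classes on a manifold, and for pull-backs of K\"ahler classes from compact manifolds. It also holds for pull-backs of nef classes from a torus, since these vanish on rational curves.
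\end{remark}

\subsection{Remarks on adjunction}

A pair $(X,S)$ is dlt if it is lc and has simple normal crossings at the general point of every lc centre. Its \emph{strata} are $X$ and the lc centres. We use the following facts, see \cite[Sect.4.2]{Kol13} and, for the analytic setting, \cite{Fuj22}. Every stratum $V$ is normal, and an intersection of strata is a union of strata. We have $(K_X+S)|_V=K_V+S_V$ for a dlt pair $(V,S_V)$, whose lc centres are the strata properly contained in $V$. We denote their complement by $V^\circ$.

Let $p:Y\to X$ be a resolution which is an isomorphism over the general point of $V$, and let $V_Y$ be the strict transform. If $G$ is an $\R$-divisor on $Y$ with $V_Y\not\subset\Supp G$, we write $G|_V$ for its restriction to $V_Y$.

\begin{lemma}\label{restrict}
In this situation, let $b>0$ and suppose that $v(G)\le b\,A_{X,S}(v)$ for all valuations $v$ over $X$. Then $w(G|_V)\le b\,A_{V,S_V}(w)$ for all valuations $w$ over $V$.
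\end{lemma}

\begin{proof}
Write $K_Y+S_Y=p^*(K_X+S)$. We may assume that $\Supp S_Y\cup\Supp G$ has simple normal crossings. By hypothesis the coefficients of $S_Y+G/b$ are at most one. The same is then true for the divisor induced on $V_Y$ by adjunction, and this is the assertion.
\end{proof}

\subsection{Minimal multiplicities}

\begin{lemma}\label{approx}
Let $X$ be a compact K\"ahler space with klt singularities, and let $\theta\in N^1(X)$ be pseudoeffective.
\begin{enumerate}
\item[a)] There is a constant $C$ such that $\sigma_v(\theta)\le CA_X(v)$ for all $v$.
\item[b)] Let $\omega$ be a K\"ahler class and $\delta>0$. There is a resolution $p:Y\to X$ such that $p^*(\theta+\omega)=[F]+\beta$, where $\beta$ is nef and $F$ is an effective $\R$-divisor with
$$v(F)\le\sigma_v(\theta)+\delta A_X(v)\qquad\text{for all }v.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W\to X$ be a log resolution. Since $X$ is klt, $A_W$ is bounded by a multiple of $A_X$. By Skoda's integrability theorem, every closed positive $(1,1)$-current $T$ on $W$ satisfies $v(T)\le C_TA_W(v)$. This proves a).

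The pull-back of $\theta+\omega$ to $W$ is big. It contains a K\"ahler current $T_0$, and a positive current $T_1$ with minimal singularities. We have $v(T_1)=\sigma_v(\theta+\omega)\le\sigma_v(\theta)$ by \cite[Sect.3]{Bou04}. For small $\eta>0$ we have $\eta\,v(T_0)\le\delta A_X(v)$ for all $v$. By \cite{Dem92} the class contains a K\"ahler current with analytic singularities which is less singular than $\eta T_0+(1-\eta)T_1$. On a log resolution it becomes the sum of a divisor $F$ and a positive current with bounded potentials. The class of the latter is nef.
\end{proof}

\subsection{Generalised pairs and their MMP}

A generalised pair on $X$ consists of a resolution $p:Y\to X$, a nef class $\beta$ on $Y$ and a simple normal crossing $\R$-divisor $B_Y$, such that $B=p_*B_Y$ is effective and $K_Y+B_Y+\beta=p^*\gamma$. We call $\gamma=K_X+B+\beta_X$ the adjoint class. The pair is klt (resp.\ lc) if the coefficients of $B_Y$ are $<1$ (resp.\ $\le1$).

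\begin{theorem}[{\cite[Thm.1.3, Thm.1.5, Sect.4, Thm.5.16]{HX26}}]\label{hx}
Let $\gamma$ be the adjoint class of a generalised klt pair on a strongly $\Q$-factorial compact K\"ahler space $X$ of dimension $n$. Every $\gamma$-negative extremal ray contains a rational curve $\Gamma$ with $\gamma\cdot\Gamma\ge-2n$.

Suppose moreover that $\beta$ is the sum of a nef class and the pull-back of a K\"ahler class on $X$. Then the $\gamma$-MMP with scaling of a K\"ahler class can be run, through strongly $\Q$-factorial compact K\"ahler spaces with klt singularities, and every such MMP terminates.
\end{theorem}

Let $X\xrightarrow{f}Z\xleftarrow{f^+}X^+$ be a bimeromorphic step of such an MMP; for a divisorial contraction $X^+=Z$. Let $p:Y\to X$ and $q:Y\to X^+$ be a common resolution. By the negativity lemma \cite[3.38, 3.39]{KM98} we have
$$p^*\gamma=q^*\gamma^++[\Delta],$$
where $\Delta$ is effective and $q$-exceptional, and
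\begin{equation}\label{support}
\Supp\Delta=p^{-1}(\Exc f).\qquad\text{For a flip also }\ \Supp\Delta=q^{-1}(\Exc f^+).
\end{equation}
The space $Z$ has rational singularities, so by \cite[Lemma 3.3]{HP16} every $\theta\in N^1(X)$ has the form $b\gamma+f^*\theta_Z$. Its \emph{transform} is $\theta^+=b\gamma^++(f^+)^*\theta_Z$. Thus $p^*\theta=q^*\theta^++b[\Delta]$.

\section{The MMP with scaling}\label{secmmp}

In this section and in Section \ref{secstrata} we keep the hypotheses of Theorem \ref{maindlt}. We set
$$\alpha=K_X+S+L,\qquad\varepsilon=1-c,$$
and fix a K\"ahler class $\omega$.

\begin{proposition}\label{gklt}
For every $t>0$, the class $\alpha+t\omega$ is the adjoint class of a generalised klt pair satisfying all the hypotheses of Theorem \ref{hx}.
\end{proposition}

\begin{proof}
Choose $0<\eta\le\varepsilon$ such that $\frac t2\omega+\eta S$ is K\"ahler. Lemma \ref{approx} gives $p^*(L+\frac t2\omega)=[F]+\beta$ with
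$$v(F)\le cA_{X,S}(v)+\tfrac\eta2A_X(v)<(1-\eta)A_{X,S}(v)+\eta A_X(v)=A_{X,(1-\eta)S}(v).$$
Define $B_Y$ by $K_Y+B_Y=p^*(K_X+(1-\eta)S)+F$, and take $\beta+p^*(\frac t2\omega+\eta S)$ as the nef part.
\end{proof}

Set $X_0=X$. Suppose that $X_0\dashrightarrow\cdots\dashrightarrow X_i$ has been constructed, and denote transforms to $X_i$ by the index $i$. Let
$$\lambda_i=\min\{t\ge0\mid\alpha_i+t\omega_i\text{ is nef}\}.$$
If $\lambda_i>0$, the next step $X_i\xrightarrow{f_i}Z_i\xleftarrow{f_i^+}X_{i+1}$ is given by an $\alpha_i$-negative extremal ray on which $\alpha_i+\lambda_i\omega_i$ vanishes. For $0<t<\lambda_i$ all these steps belong to an $(\alpha+t\omega)$-MMP with scaling. So by Theorem \ref{hx} and Proposition \ref{gklt} the $\alpha$-MMP with scaling can be run, and
\begin{equation}\label{tozero}
\text{if it is infinite, then }\lambda_i\text{ decreases to }0.
\end{equation}

Let $\Delta_i\ge0$ be the exceptional divisor by which the pull-backs of $\alpha_i$ and $\alpha_{i+1}$ differ. It satisfies \eqref{support}. For $\theta\in N^1(X)$ and a common resolution $p:Y\to X$, $q:Y\to X_i$ we have
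$$p^*\theta=q^*\theta_i+[G_i(\theta)],$$
where $G_i(\theta)$ is a linear combination of $\Delta_0,\dots,\Delta_{i-1}$. By the negativity lemma, $G_i(\theta)$ is the only $q$-exceptional divisor that has the same degree as $p^*\theta$ on all $q$-contracted curves. It is linear in $\theta$, and
\begin{align}
v(G_i(K_X+S))&=A_{X_i,S_i}(v)-A_{X,S}(v),\label{GK}\\
G_i(\alpha+t\omega)&=\sum_{j<i}\Bigl(1-\frac t{\lambda_j}\Bigr)\Delta_j.\label{Galpha}
\end{align}

\begin{lemma}\label{Gsigma}
If $\theta$ is pseudoeffective, then $v(G_i(\theta))\le\sigma_v(\theta)$ for all $i$ and $v$.
\end{lemma}

\begin{proof}
For $t,\delta>0$ write $p^*(\theta+t\omega)=[F]+\beta$ as in Lemma \ref{approx}, on a resolution dominating $X_i$. Then $G_i(\theta+t\omega)-F$ is $q$-nef, and its push-forward to $X_i$ is $-q_*F\le0$. The negativity lemma gives $G_i(\theta+t\omega)\le F$. Now let $t$ and $\delta$ tend to zero.
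\end{proof}

Applying the lemma to $L$ and using \eqref{GK}, we obtain the basic inequality
\begin{equation}\label{basic}
A_{X_i,S_i}(v)\ \ge\ \varepsilon A_{X,S}(v)+v(G_i(\alpha)).
\end{equation}
Both terms on the right are non-negative. If the left side vanishes, then $v$ is an lc place of $(X,S)$, and by \eqref{support} the map $X\dashrightarrow X_i$ is an isomorphism at the general point of its centre. Therefore $(X_i,S_i)$ is dlt. Its strata are the transforms of those strata of $(X,S)$ at whose general point $X\dashrightarrow X_i$ is an isomorphism.

\section{Limits of divisors}\label{seclimits}

The next statement is an abstract form of \cite[Sect.3]{HW26}, and we follow their argument. We use two results from that paper about a compact K\"ahler manifold $W$. Call an ideal $\sI\ne0$ \emph{bounded} by a K\"ahler class $\Theta$ if $\mu^*\Theta-[F]$ is nef for a log resolution $\mu$ with $\mu^{-1}\sI=\sO(-F)$.
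\begin{itemize}
\item A decreasing sequence of integrally closed ideals bounded by a fixed K\"ahler class is stationary \cite[Lemma 2.1]{HW26}.
\item If $u$ runs through quasi-plurisubharmonic functions with a uniform lower bound for $dd^cu$, the multiplier ideals $\sJ(u)$ are bounded by a fixed K\"ahler class \cite[Lemma 2.2]{HW26}.
\end{itemize}

\begin{proposition}\label{limits}
Let $W$ be a compact K\"ahler manifold with a K\"ahler class $\Theta$. Let $F_i$ be effective $\R$-divisors on projective resolutions $\mu_i:Y_i\to W$ such that $\mu_i^*\Theta-[F_i]$ is nef. Suppose that $w(F_i)$ is non-decreasing in $i$ for every valuation $w$, and let $\varphi(w)$ be its limit.
\begin{enumerate}
\item[a)] For every $\delta>0$ and all $i\gg0$ we have $\varphi(w)-w(F_i)\le\delta A_W(w)$ for all $w$.
\item[b)] There is a countable set $\sE\subset\R$ with the following property. If $w_j$ are integral valuations such that $A_W(w_j)$ is bounded and $\varphi(w_j)$ converges, then the limit lies in $\sE$.
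\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Proof of a).} Fix an integer $s>0$. We may assume that $F_i+\Exc\mu_i$ has simple normal crossing support, and that there is an exceptional divisor $E_i\ge0$ with $-E_i$ relatively ample. For $0<\eta\ll1$, depending on $i$, the class $2\mu_i^*\Theta-[F_i+\eta E_i]$ is K\"ahler. So $2\Theta$ contains a positive current with the singularities of $F_i+\eta E_i$. For small $\eta$ we also have $\sJ(s(F_i+\eta E_i))=\sJ(sF_i)$.

By the two results above, the decreasing sequence $\sJ(sF_i)$ is eventually equal to an ideal $\sI_s$. The standard estimates for multiplier ideals \cite[Sect.5]{BFJ08} give, for $i\gg0$,
\begin{equation}\label{squeeze}
\frac{w(\sI_s)}s\le w(F_i)\le\varphi(w)\le\frac{w(\sI_s)+A_W(w)}s .
\end{equation}

\emph{Proof of b).} Fix a tower of resolutions $\cdots\to W_2\to W_1\to W$ with simple normal crossing divisors $\Sigma_s\subset W_s$. We require that $\sI_s$ becomes invertible on $W_s$, and that $\Sigma_s$ contains its zero set, the exceptional locus and the preimage of $\Sigma_{s-1}$.

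Suppose that $A_W(w_j)\le C$. The sum of the non-negative integers $w_j(Q)$ over the components $Q$ of $\Sigma_s$ is at most $A_{W_s}(w_j)\le C$. After passing to a diagonal subsequence, each $w_j(Q)$ is eventually equal to a constant $c_s(Q)$. By \eqref{squeeze},
$$\lim_j\varphi(w_j)=\lim_s\frac1s\sum_{Q\subset\Sigma_s}c_s(Q)\ord_Q(\sI_s).$$
It remains to see that there are only countably many possible families $(c_s)$.

The integers $\lim_jw_j(K_{W_s/W})$ are non-decreasing in $s$ and at most $C$. So they are constant for $s\ge s_0$. Hence $c_s(Q)=0$ whenever $Q$ is exceptional over $W_{s_0}$. It follows that for $s\ge s_0$ the value $c_s(Q)$ does not change under strict transform. Thus the family $(c_s)$ is determined by $s_0$ and by one function on a countable set, namely the prime divisors of $W_{s_0}$ that occur in some $\Sigma_s$. This function has non-negative integer values and total sum at most $C$, so it has finite support.
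\end{proof}

\section{Valuations with prescribed fractional parts}\label{secfrac}

Let $\gamma$ be an automorphism of finite order. We say that a function $h\ne0$ has \emph{$\gamma$-weight} $a\in\R/\Z$ if $\gamma^*h=e^{2\pi ia}h$. We need two known results.

\begin{theorem}[{OpenAI, see \cite[Thm.4.1]{HW26}}]\label{oai}
Let $(U_j,o_j)$ be a sequence of algebraic Gorenstein klt germs of fixed dimension $d\ge2$. Let $\gamma_j$ be an automorphism of finite order of an affine representative. Suppose that it fixes $o_j$, and that the canonical sheaf has a semi-invariant generator. After passing to a subsequence, there are a constant $C$, an integer $\ell>0$ and valuations $u_j$ with centre $o_j$ such that
$$A_{U_j}(u_j)\le C\qquad\text{and}\qquad u_j(h)\equiv\ell a\pmod\Z$$
for every rational function $h$ of $\gamma_j$-weight $a$.
\end{theorem}

\begin{proposition}[{\cite[Prop.4.2]{HW26}}]\label{alg}
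Let a finite group $G$ act faithfully on an analytic Gorenstein klt germ $(U,o)$. There are an algebraic Gorenstein klt germ $(U',o')$ with a faithful $G$-action, and equivariant projective log resolutions $Y\to U$ and $Y'\to U'$ whose fibres over $o$ and $o'$ are equivariantly isomorphic. The isomorphism respects the exceptional divisors and their discrepancies. It also respects the representations of the stabilisers on the tangent spaces and on the normal lines of these divisors.
\end{proposition}

The following consequence is essentially \cite[Prop.4.3]{HW26}. We need the congruence for all weights at once, so we give a proof.

\begin{lemma}\label{analytic}
Theorem \ref{oai} holds for analytic Gorenstein klt germs of dimension $d\ge1$ and germs of meromorphic functions.
\end{lemma}

\begin{proof}
For $d=1$ we linearise $\gamma_j$ and take a suitable multiple of $\ord_{o_j}$, with factor in $(0,1]$. Let $d\ge2$. Apply Proposition \ref{alg} to $G_j=\langle\gamma_j\rangle$, and Theorem \ref{oai} to the germs $U_j'$. Semi-invariant generators exist because $G_j$ fixes $o_j'$. We obtain $C$, $\ell$ and valuations $u_j'$. From now on we drop the index $j$.

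Let $y$ be a general point of the centre of $u'$ on $Y'$, and take a $G$-invariant affine neighbourhood of $y$. On it, the ideal of the fixed locus of $\gamma^\ell$ is generated by functions of $\gamma$-weight $a$ with $\ell a\ne0$. They have non-integral, hence positive, value under $u'$. So $\gamma^\ell$ fixes $y$. Replace $(u',\ell,C)$ by $(d!\,u',d!\,\ell,d!\,C)$. Then $g=\gamma^\ell$ also preserves each of the exceptional divisors $E_1',\dots,E_r'$ through $y$.

The field of $g$-invariant rational functions is generated over the $G$-invariant ones by a single $\gamma$-semi-invariant function. This function and all $G$-invariant functions have integral value. The extension is a Kummer extension in residue characteristic zero, so $u'$ is integral on all $g$-invariant functions. A function $h$ of $g$-weight $a$ is the product of a $g$-invariant and a $\gamma$-semi-invariant function. Hence $u'(h)\equiv a$.

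Now regard $y$ as a point of $Y$. Choose $g$-semi-invariant coordinates $z_1,\dots,z_d$ at $y$ such that $E_k=\{z_k=0\}$ corresponds to $E_k'$ for $k\le r$. Let $a_k\in(0,1]$ be the $g$-weight of $z_k$, and let $u$ be the monomial valuation with $u(z_k)=a_k$. Its centre on $U$ is $o$, and $u(h)\equiv a$ if $h$ has $g$-weight $a$. For $k\le r$ the number $u'(E_k')$ is positive and congruent to $a_k$, so $a_k\le u'(E_k')$. Therefore
$$A_U(u)\le\sum_{k\le r}u'(E_k')\,A_{U'}(\ord_{E_k'})+d\le A_{U'}(u')+d\le C+d.\qedhere$$
\end{proof}

\begin{proposition}\label{frac}
Let $(X_j,S_j)$ be dlt pairs with $S_j$ reduced. Let $V_j$ be strata of fixed dimension $d\ge1$, and let $x_j\in V_j^\circ$. Let $\Lambda_j$ be a finite subgroup of the class group of the germ $(X_j,x_j)$, and let $\chi_j\in\Hom(\Lambda_j,\R/\Z)$.

After passing to a subsequence, there are a constant $C$, an integer $\ell>0$ and integral valuations $w_j$ over $V_j$ with centre $x_j$ such that
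$$A_{V_j,S_{V_j}}(w_j)\le C\qquad\text{and}\qquad w_j(D|_{V_j})\equiv\ell\chi_j(D)\pmod\Z$$
for every germ of a Weil divisor $D$ whose class is in $\Lambda_j$ and whose support does not contain $V_j$.
\end{proposition}

\begin{proof}
We work with germs and drop the index $j$. Enlarging $\Lambda$ and extending $\chi$, we may assume that $K_X+S\in\Lambda$. Let $\pi:\tilde X\to X$ be the abelian cover defined by $\Lambda$. It is \'etale in codimension one, and there is a single point $o$ over $x$. Its Galois group is dual to $\Lambda$. So there is an element $\gamma$ such that, for each $D$ with class in $\Lambda$, the divisor $\pi^*D$ has an equation $h_D$ of $\gamma$-weight $\chi(D)$.

The pair $(\tilde X,\pi^*S)$ is dlt, because $\pi$ is crepant and \'etale over the smooth locus. Since $x\in V^\circ$, every component of $U=\pi^{-1}(V)$ is a minimal stratum through $o$. Hence $U$ is irreducible and normal, and adjunction gives a klt pair on $U$. The divisor $K_{\tilde X}+\pi^*S$ is Cartier, so the boundary of this pair is integral, hence zero. Thus $U$ is Gorenstein klt, it is preserved by $\gamma$, and $K_U=\pi^*(K_V+S_V)$.

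Let $u$ be the valuation given by Lemma \ref{analytic}, and let $w$ be its restriction to $V$. Functions on $V$ have weight zero, so $w$ is integral. We have $A_{V,S_V}(w)=A_U(u)$ by the ramification formula \cite[5.20]{KM98}, and
$$w(D|_V)=u(h_D|_U)\equiv\ell\chi(D).$$
Finally, $w$ is reached by repeatedly blowing up its centre \cite[2.45]{KM98}. All these centres lie over $x$, so $w$ is a valuation over $V$ itself and not only over the germ.
\end{proof}

\section{Termination along the strata}\label{secstrata}

We return to the situation of Section \ref{secmmp}. Throughout this section we make the following

\medskip
\noindent{\bf Assumption.} The $\alpha$-MMP with scaling of $\omega$ is infinite.
\medskip

The classes $\alpha+\lambda_i\omega$ are pseudoeffective, so by \eqref{tozero} the class $\alpha$ is pseudoeffective. By Lemma \ref{Gsigma}, every contracted divisor occurs in the negative part of $\alpha$. This has finitely many components \cite[Thm.3.12]{Bou04}. So all but finitely many steps are flips.

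Call a stratum $V$ of $(X,S)$ \emph{persistent} if every map $X\dashrightarrow X_i$ is an isomorphism at its general point. We write $V_i\subset X_i$ for its transform. For $i\gg0$ these are all the strata of $(X_i,S_i)$. The strict transform of a persistent stratum is contained in no $\Delta_j$. So for a valuation $w$ over $V$ we can define
$$e_i(\theta,w)=w(G_i(\theta)|_V),\qquad a_i(w)=A_{V_i,S_{V_i}}(w).$$
By adjunction we have $e_i(K_X+S,w)=a_i(w)-a_0(w)$.

The next lemma converts a transcendental class into a local Weil divisor.

\begin{lemma}\label{local}
Suppose that $\theta\in N^1(X)$ has the same degree as a class $\xi\in H^2(X,\Z)$ on every rational curve. Let $V$ be a persistent stratum of positive dimension, and let $x\in V_i$. There is a $\Q$-Cartier Weil divisor $D$ on the germ $(X_i,x)$, not containing $V_i$, such that
$$e_i(\theta,w)\equiv w(D|_{V_i})\pmod\Z$$
for every integral valuation $w$ over $V$ whose centre on $V_i$ contains $x$.
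\end{lemma}

\begin{proof}
Choose a common resolution $p:Y\to X$, $q:Y\to X_i$, with $q$ projective and an isomorphism over the general point of $V_i$.

The fibres of $q$ are rationally chain connected. For algebraic klt germs this is the theorem of \cite{HM07}. Proposition \ref{alg}, applied to the index one cover, gives it for one resolution of that cover. The property is preserved by smooth blow-ups and by taking images, so it holds for $q$.

Hence the class of every $q$-contracted curve is a rational combination of classes of rational curves \cite[IV.3.13.3]{Kol96}. So $G_i(\theta)$ and $p^*\xi$ have the same degree on all $q$-contracted curves. These degrees determine $G_i(\theta)$, so it is a $\Q$-divisor.

Since $R^2q_*\sO_Y=0$, over a small Stein neighbourhood of $x$ the class $p^*\xi$ is the Chern class of a line bundle. This bundle has a section whose divisor $D_Y$ does not contain the strict transform of $V$. The $\Q$-divisor $G_i(\theta)-D_Y$ has degree zero on all $q$-contracted curves, and $X_i$ has rational singularities. By \cite[12.1.4]{KM92} it is, near $x$, the pull-back of a $\Q$-Cartier divisor $D$. We have $D=-q_*D_Y$, so $D$ has integer coefficients. Finally $e_i(\theta,w)-w(D|_{V_i})=w(D_Y|_V)$ is an integer.
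\end{proof}

Choose a basis $\rho_1,\dots,\rho_m$ of the $\Q$-vector space spanned by $1$ and the $r_j$. Then
$$\alpha=\sum_{k=1}^m\rho_k\theta_k,$$
where each $\theta_k$ is a rational linear combination of $K_X+S$ and the $L_j$. After rescaling the basis, each $\theta_k$ satisfies the hypothesis of Lemma \ref{local}.

\begin{theorem}\label{strata}
Let $V$ be a persistent stratum. For $i\gg0$ the flipping locus $\Exc f_i$ is disjoint from $V_i$, and the flipped locus $\Exc f_i^+$ is disjoint from $V_{i+1}$.
\end{theorem}

\begin{proof}
By \eqref{support}, each of the two assertions says that $\Delta_i$ does not meet the strict transform of $V$. We argue by induction on $\dim V$. For a point there is nothing to prove.

Let $\dim V\ge1$. By induction there is an index $i_1$ such that all steps from $X_{i_1}$ on are flips, and are isomorphisms near the strata properly contained in $V_i$. Let $W$ be a K\"ahler resolution of $V$ which is also a log resolution of $(V_{i_1},S_{V_{i_1}})$.

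\smallskip
\emph{Step 1. There is a constant $C_1$ such that for all $i\ge i_1$, all $k$ and all $w$,}
\begin{align}
|e_i(\theta_k,w)|&\le C_1a_i(w),\label{bound1}\\
A_W(w)&\le C_1a_i(w)\quad\text{\emph{if the centre of $w$ on $V_i$ meets $V_i^\circ$.}}\label{bound2}
\end{align}

Lemmas \ref{Gsigma} and \ref{restrict} give $e_i(L,w)\le c\,a_0(w)$ and $e_i(L_j,w)\le Ca_0(w)$. As in \eqref{basic}, the first inequality yields
\begin{equation}\label{basicV}
a_i(w)\ge\varepsilon a_0(w)+e_i(\alpha,w).
\end{equation}
In particular $a_0\le a_i/\varepsilon$. So $|e_i(K_X+S,w)|$ and the numbers $e_i(L_j,w)$ are bounded above by a fixed multiple of $a_i(w)$. On the other hand,
$$\sum_jr_je_i(L_j,w)=e_i(\alpha,w)+a_0(w)-a_i(w)\ge-a_i(w).$$
Since all $r_j$ are positive, this bounds each $e_i(L_j,w)$ from below. We obtain \eqref{bound1}.

The divisor $G_{i_1}(K_X+S)$ is at most a multiple of $G_{i_1}(\alpha)=\sum_{j<i_1}\Delta_j$, and $G_{i_1}(\alpha)\le G_i(\alpha)$. So by \eqref{basicV} the function $a_{i_1}$ is bounded by a fixed multiple of $a_i$. Write the pull-back of $K_{V_{i_1}}+S_{V_{i_1}}$ as $K_W+B_W$. If the centre of $w$ on $V_i$ meets $V_i^\circ$, then its centre on $V_{i_1}$ meets $V_{i_1}^\circ$. So $w$ vanishes on the components of $B_W$ with coefficient one. If $0\le b<1$ bounds the other coefficients, we get $a_{i_1}(w)\ge(1-b)A_W(w)$. This proves \eqref{bound2}.

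\smallskip
\emph{Step 2. Uniform convergence.} By \eqref{Galpha}, the divisors
$$F_i=G_i(\alpha+\lambda_i\omega)|_V=\sum_{j<i}\Bigl(1-\frac{\lambda_i}{\lambda_j}\Bigr)\Delta_j|_V$$
are effective and non-decreasing in $i$. We view them on projective resolutions of $W$. The class $(\alpha+\lambda_i\omega)|_V-[F_i]$ is the pull-back of $\alpha_i+\lambda_i\omega_i$, so it is nef. Hence Proposition \ref{limits} applies with a sufficiently large K\"ahler class $\Theta$ on $W$. Let $\varphi$ be the limit function and $\sE$ the countable set that it provides.

Since $\lambda_i\to0$, we have $\varphi(w)=\sum_{j\ge0}w(\Delta_j|_V)$. Thus $w(F_i)\le e_i(\alpha,w)\le\varphi(w)$, and we obtain
\begin{equation}\label{uniform}
0\le\varphi(w)-e_i(\alpha,w)\le\delta_iA_W(w)\quad\text{for all }w,\qquad\text{where }\delta_i\to0.
\end{equation}

\smallskip
\emph{Step 3. Bounded indices.} For $i\ge i_1$ and $x\in V_i^\circ$, choose divisors $D_1,\dots,D_m$ for $\theta_1,\dots,\theta_m$ by Lemma \ref{local}. They generate a finite subgroup $\Lambda(i,x)$ of the local class group. We claim that there is an integer $R>0$ which annihilates $\Lambda(i,x)$ for all $i\gg0$ and all $x\in V_i^\circ$.

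Otherwise there are $i_j\to\infty$ and points $x_j$ such that the order of $\Lambda_j=\Lambda(i_j,x_j)$ tends to infinity. Evaluation at $D_1,\dots,D_m$ embeds $H_j=\Hom(\Lambda_j,\R/\Z)$ in the torus $(\R/\Z)^m$. After passing to a subsequence, the $H_j$ converge in the Hausdorff topology to a closed subgroup $H$. A torus has no small subgroups, so if $H$ were finite, $H_j$ would inject into $H$ for large $j$. Thus $H$ is infinite. It therefore contains the image of a line $\R y$ with $y\in\Z^m\setminus\{0\}$.

Let $\tau$ be any real number. Choose $\chi_j\in H_j$ converging to $\tau y$. Proposition \ref{frac} gives a subsequence, an integer $\ell>0$ and integral valuations $w_j$ with centre $x_j$, such that $a_{i_j}(w_j)$ is bounded and
$$e_{i_j}(\theta_k,w_j)\equiv\ell\chi_j(D_k)\pmod\Z.$$
By \eqref{bound1} the left side is bounded. Along a further subsequence it converges to $\ell\tau y_k+z_k$ with $z_k\in\Z$. By \eqref{bound2} the numbers $A_W(w_j)$ are bounded. So by \eqref{uniform},
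$$\ell\tau\sum_k\rho_ky_k+\sum_k\rho_kz_k=\lim_je_{i_j}(\alpha,w_j)=\lim_j\varphi(w_j)\in\sE.$$
The $\rho_k$ are linearly independent over $\Q$, so $\sum\rho_ky_k\ne0$. Hence $\tau$ is determined by $\ell$, the integers $z_k$ and an element of $\sE$. This leaves only countably many values for the arbitrary real number $\tau$, a contradiction.

\smallskip
\emph{Step 4. Conclusion.} Suppose that $\Delta_i|_V\ne0$ for infinitely many $i\ge i_1$. For these $i$, the sets $\Exc f_i\cap V_i$ and $\Exc f_i^+\cap V_{i+1}$ are non-empty. They lie in $V_i^\circ$ and $V_{i+1}^\circ$ respectively.

The divisor $G_{i+1}(K_X+S)-G_i(K_X+S)$ is a multiple $b_i\Delta_i$, so
$$a_{i+1}(w)-a_i(w)=b_i\,w(\Delta_i|_V)\qquad\text{for all }w.$$
If $b_i\le0$, choose a point in $\Exc f_i\cap V_i$. If $b_i>0$, choose a point in $\Exc f_i^+\cap V_{i+1}$. In both cases the point lies on the side with the larger log discrepancies. Apply Proposition \ref{frac} to these points, with trivial groups. Along a subsequence we obtain integral valuations $w_i$ such that \emph{both} $a_i(w_i)$ and $a_{i+1}(w_i)$ are bounded.

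By \eqref{support} we have $w_i(\Delta_i|_V)>0$, and the centres of $w_i$ on $V_i$ and $V_{i+1}$ lie in the exceptional loci. So they lie in $V_i^\circ$ and $V_{i+1}^\circ$. By Step 3 and Lemma \ref{local}, for large $i$ the numbers $e_i(\theta_k,w_i)$ and $e_{i+1}(\theta_k,w_i)$ belong to $\frac1R\Z$. By \eqref{bound1} they are bounded. Therefore the positive numbers
$$w_i(\Delta_i|_V)=\sum_k\rho_k\bigl(e_{i+1}(\theta_k,w_i)-e_i(\theta_k,w_i)\bigr)$$
belong to a finite set. But by \eqref{uniform} and \eqref{bound2},
$$w_i(\Delta_i|_V)\le\delta_iA_W(w_i)\longrightarrow0.$$
This is a contradiction.
\end{proof}

\section{Running the MMP -- Proof of Theorems \ref{main} and \ref{maindlt}}

\begin{proof}[Proof of Theorem \ref{maindlt}]
We saw in Section \ref{secmmp} that the MMP can be run. Suppose that it is infinite. The space $X$ is itself a persistent stratum. So by Theorem \ref{strata} the flipping locus is empty for $i\gg0$, which is absurd.

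Thus the MMP ends with a space $X_i$. If $\alpha_i$ is nef, then $\alpha$ is pseudoeffective, because $G_i(\alpha)\ge0$. If $X_i$ is a Mori fibre space, it is covered by $\alpha_i$-negative curves that avoid the image of $G_i(\alpha)$. Then $\alpha$ is not pseudoeffective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{maindlt} with $S=0$. The condition on the $L_j$ holds by Lemma \ref{approx}\,a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{coradapted}]
The class $K_X$ is pseudoeffective by \cite{Ou25}. By Theorem \ref{main} with $L=0$, we may replace $X$ by a terminal minimal model and $M$ by its transform. Choose $r>0$ such that $rK_X$ is Cartier, and $b>0$ such that $\sigma_v(bM)\le\frac12A_X(v)$ for all $v$. Set $n=\dim X$. Since $K_X$ is nef, Theorem \ref{main} applies to $L=bM+2nrK_X$.

We claim that every step of the $(K_X+L)$-MMP is $K$-trivial, and that $rK$ stays nef and Cartier. Suppose that this holds up to $X_i$, and let $0<t<\lambda_i$. By Proposition \ref{gklt}, the class $K_X+bM+t\omega$ is the adjoint class of a generalised klt pair. It is negative on the rays of the previous steps and on the next ray. By Theorem \ref{hx}, its degree on some curve $\Gamma$ in the next ray is at least $-2n$. Thus
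$$0>(K_{X_i}+L_i+t\omega_i)\cdot\Gamma\ge-2n+2n\,(rK_{X_i}\cdot\Gamma),$$
where $L_i$ is the transform of $L$. Hence $K_{X_i}\cdot\Gamma=0$. By the relative base point free theorem $rK_{X_i}$ descends to a line bundle on $Z_i$, and the claim follows.

The final space $X'$ is crepant to $X$, so it has canonical singularities. Both $K_{X'}$ and $(1+2nr)K_{X'}+bM'$ are nef.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corzariski}]
For a), apply Theorem \ref{main} to a small multiple of the line bundle.

For b), let $T$ be the curvature current. By the openness theorem \cite{GZ15} and compactness, $\sJ((1+2\eta)T)=\sO_X$ for some $\eta>0$. So $\sigma_v(-K_X)\le v(T)\le A_X(v)/(1+2\eta)$. Apply Theorem \ref{main} to $L=-(1+\eta)K_X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corgen}]
Let $p:Y\to X$ be a log resolution on which $\beta$ is nef. Write $p_*^{-1}B+\Exc p=S+\sum b_jQ_j$, with $S$ reduced and $0<b_j<1$. The pair $(Y,S+\sum Q_j)$ is lc, so $\sum v(Q_j)\le A_{Y,S}(v)$. Hence Theorem \ref{maindlt} applies to $(Y,S)$ and $L=\sum b_jQ_j+\beta$.

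We have $\alpha=K_Y+S+L=p^*(K_X+B+\beta_X)+[E]$, where $E\ge0$ is $p$-exceptional. So the MMP ends with a space $Y_i$ on which $\alpha_i$ is nef. The divisor $E-G_i(\alpha)$ is nef over $X$, and its push-forward to $X$ is $\le0$. The negativity lemma gives $E\le G_i(\alpha)$. Thus $E$ is contracted, and discrepancies do not decrease from $X$ to $Y_i$. They increase strictly along the contracted divisors of $X$. So $Y_i$ is a log minimal model of $(X,B+\beta)$.
\end{proof}

We end with two known examples, which show that the hypotheses of Theorem \ref{main} are needed.

\begin{example}\label{exa}
Let $X\subset\PP^3\times\PP^3$ be a general complete intersection of bidegrees $(1,1)$, $(1,1)$, $(2,2)$. By \cite[Sect.6]{Ogu14} it is a Calabi--Yau threefold of Picard number two. Infinitely many nef cones of flops of $X$ accumulate at each of the two irrational boundary rays of its movable cone. A small class $L\ne0$ on one of these rays is pseudoeffective and satisfies (b). The $(K_X+L)$-MMP with scaling is an infinite sequence of flops.
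\end{example}

\begin{example}\label{exb}
This is Cutkosky's construction \cite{Cut86}. Let $H$ and $D$ be ample divisors on an abelian surface $A$ such that $\tau=\sup\{t\mid H-tD\text{ is nef}\}$ is irrational and less than one. Let $\pi:X=\PP(\sO_A\oplus\sO_A(D))\to A$, and let $S$ be the section with $S|_S=-D$. Then $S'=S+\pi^*D$ is nef, and $-K_X=S+S'$.

The class $\pi^*H+\tau S$ is nef, and $(\pi^*H+tS)|_S$ is not pseudoeffective for $t>\tau$. So $\pi^*H+S$ has the irrational minimal multiplicity $1-\tau$ along $S$. It has no minimal model, since on such a model the negative part would be given by a $\Q$-divisor. However, for every positive integer $k$ the $\Q$-line bundle
$$L=-K_X+\tfrac1k(\pi^*H+S)$$
satisfies $\sigma_v(L)\le(1+\frac1k)\,v(S)\le(1+\frac1k)A_X(v)$.
\end{example}

\end{document}
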